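\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pn}[1]{[\![#1]\!]}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[A KMT theorem for singular SPDEs]{From random walks to singular SPDEs:\\ a Koml\'os--Major--Tusn\'ady theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Koml\'os--Major--Tusn\'ady theorem for regularity structures. A noise with i.i.d.\ entries and $p$ moments is coupled with white noise so that the renormalised models converge at the optimal polynomial rate. For the KPZ equation at mesh $\eps$ the uniform error is $\eps^{1/2-3/p-o(1)}$, and no coupling improves the exponent.
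\end{abstract}

\maketitle

\section{Introduction}

Let $S^{(n)}$ be the rescaled random walk on $[0,1]$ built from i.i.d.\ centred real variables $\xi_i$ of unit variance. By Donsker's theorem it converges in law to a Brownian motion $B$. The \textit{Koml\'os--Major--Tusn\'ady (KMT) theorem} \cite{KMT,Major} gives the speed. If $\E|\xi|^p<\infty$ with $p>2$, the two processes can be coupled so that
\begin{equation*}
\sup_{t\le1}|S^{(n)}_t-B_t|=o(n^{1/p-1/2})\quad\text{in probability},
\end{equation*}
and this exponent is best possible. In $\alpha$-H\"older topology, convergence holds for $\alpha<1/2-1/p$ \cite{Lamperti}.

These statements do not pass to equations driven by the walk, whose solutions are not continuous functions of the path. For this reason Breuillard, Friz and Huesmann \cite{BFH} proved Donsker's theorem in rough path topology. Their moment assumption was later weakened by Chevyrev \cite{Chevyrev}, and a small polynomial rate was obtained by Friz and Kifer \cite{FK}.

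Singular stochastic PDEs raise the same problem in several variables, with Hairer's \textit{models} \cite{Hairer} in place of rough paths. Give $\R^d$ an integer scaling $\mathfrak s$, with dilations $\delta_\lambda x=(\lambda^{\mathfrak s_i}x_i)_i$ and homogeneous dimension $D=\sum\mathfrak s_i$. The increments of the walk become the noise
\begin{equation}\label{noise}
\zeta_\eps(x)=\eps^{-D/2}\sum_{z\in\Z^d}\varphi_z(\delta_{1/\eps}x-z),\qquad \eps\in\{\tfrac12,\tfrac14,\dots\}.
\end{equation}
The $\varphi_z$ are i.i.d.\ centred smooth $\R^m$-valued functions supported in a fixed ball, with $\E\|\varphi\|_{C^k}<\infty$ for all $k$. We require that $\xi_z=\int\varphi_z$ have identity covariance. The basic example is $\varphi_z=\xi_z\phi$ with $\phi$ fixed and $\xi_z$ of arbitrary law, coin tosses for instance. Poisson shot noise is another. We say that the noise has $p$ moments if $\E\|\varphi\|_\infty^p<\infty$; the value $p=\infty$ means that all moments are finite.

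The analogue of Donsker's theorem is known here as weak universality. Given enough moments, it was proved for the KPZ equation by Hairer and Shen \cite{HairerShen}, for $\Phi^4_3$ by Shen and Xu \cite{ShenXu}, for the planar Anderson model by Chouk, Gairing and Perkowski \cite{CGP}, and for large classes of equations by Chandra and Hairer \cite{CH} and Duch \cite{Duch}. These are statements of convergence in law. Rates have been studied for mollified white noise, where a coupling is given in advance. The general theory \cite{CH,HairerSteele} yields convergence of the models, and the sharp strong rate for KPZ was found recently by Gerencs\'er, Hsu and Steele \cite{GHS}. We know of no analogue of the KMT theorem.

To state one, give the noise the regularity $-D/2-\kappa$. Assumption (H) of Section~\ref{SecSetting} is a power counting condition on the regularity structure. In the standard examples it allows every generic $\kappa$ for which the equation stays subcritical. Let $Z_\eps$ be the BPHZ model of $\zeta_\eps$; if $p<\infty$, its constants are computed after the truncation described in Section~\ref{SecFinite}. Let $Z$ be the BPHZ model of an $\R^m$-valued white noise $W$, and let $\|\cdot\,;\cdot\|_\KK$ be the model distance on a compact set $\KK$.

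\begin{theorem}\label{ThmMain}
Assume (H), and let the noise have $p$ moments, where $D/\kappa<p\le\infty$. For each $\eps$ there is a coupling of $\zeta_\eps$ and $W$ such that, for every compact $\KK$,
\begin{equation*}
\PP\big(\|Z_\eps;Z\|_\KK>\eps^a\big)\to0\qquad\text{whenever}\quad 0<a<\kappa-\frac Dp .
\end{equation*}
If $p=\infty$, then moreover $\E\|Z_\eps;Z\|_\KK^q=O(\eps^{aq})$ for all $q<\infty$. The coupling depends neither on $\kappa$ nor on the regularity structure.
\end{theorem}

For $D=1$ and $\kappa=1/2-\alpha$ the exponent reads $1/2-\alpha-1/p$. It is positive exactly in Lamperti's range, and it becomes the KMT exponent as $\alpha\to0$. For $\Phi^4_3$ one has $D=5$, and generic $\kappa<1/2$ are allowed.

Solutions are locally Lipschitz functions of the model, so they inherit the rate. Consider
\begin{equation}\label{SPDE}
\partial_tu_\eps=\Delta u_\eps+F(u_\eps)(\nabla u_\eps,\nabla u_\eps)+V(u_\eps)\zeta_\eps+\text{counterterms},
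\end{equation}
with smooth $F,V$ and a fixed smooth initial condition, on a torus whose side is a large integer. The noise is periodised, and is either a space-time noise in one space dimension ($D=3$) or a spatial noise in two or three dimensions ($D=2,3$). This covers the KPZ equation, the nonlinear stochastic heat equation and the generalised Anderson model. Put $\gamma=2-D/2$, and let $u$ be the usual BPHZ solution driven by $W$.

\begin{corollary}[KMT for singular SPDEs]\label{CorSPDE}
Let the noise have $p>D/\gamma$ moments. Under the coupling of Theorem~\ref{ThmMain}, for every $a<\gamma-D/p$,
\begin{equation*}
\PP\Big(u\text{ exists up to time }1\text{ and }\sup_{t\le1,\,x}|u_\eps-u|>\eps^a\Big)\to0 .
\end{equation*}
\end{corollary}

The threshold $D/\gamma$ agrees with the heuristic in \cite{CGP}. The exponents $\kappa-D/p$ and $\gamma-D/p$ cannot be increased by any choice of coupling; see Proposition~\ref{PropSharp}.

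A coupling that only controls sums of the noise is of little use here, because a model also contains renormalised products. We need a coupling that is \textit{local at every scale}: the Haar coefficient of $W$ on a box should be determined by the noise in that box, up to independent randomisation. We obtain one by running the dyadic scheme of \cite{KMT} conditionally on the unordered sample in each box. Conditioning of this kind appears in the work of Chatterjee \cite{Chatterjee} and of Bhattacharjee and Goldstein \cite{BG} on exchangeable sequences, and Davie \cite{Davie} used dyadic couplings for SDEs.

We then compare the two models scale by scale. Raising a cut-off in the kernels, and summing the relevant terms from large scales downwards, is the idea of Duch's flow approach \cite{Duch}; see \cite{CF,BM} for its formulation with trees. Here the noise is cut off as well, so that the locality of the coupling can be used, and Rosenthal's inequality replaces the analysis of cumulants. No previous BPHZ convergence theorem is needed.

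\begin{remark}
We determine the exponent only, and not the logarithmic corrections. Independence of the $\varphi_z$ is essential to our coupling.
\end{remark}

\section{Renormalised models and layered noises}\label{SecSetting}

We work in the setting of \cite{Hairer,BHZ}. Let $\DD=\{1,\frac12,\frac14,\dots\}$ and $\|x\|=\max_i|x_i|^{1/\mathfrak s_i}$, and write $|k|=\sum\mathfrak s_ik_i$ for a multi-index. A \textit{kernel of order $\beta$} is a sum $K=\sum_{\nu\in\DD}K_\nu$. Each $K_\nu$ is smooth, is supported in the ball of radius $\nu$, annihilates polynomials up to a large degree, and satisfies $|\partial^kK_\nu|\lesssim\nu^{\beta-D-|k|}$.

Our trees are those generated by a complete rule \cite[Section 5]{BHZ}; connected subtrees of trees are again trees. The root is called $o$. A vertex carries at most one component of the noise, and $N(\tau)$ counts the noises. An edge $e$ runs away from the root, from $e_-$ to $e_+$, and carries a kernel $K_e$ of order $\beta_e$. Derivatives of kernels count as kernels. We write $\tau^n$ for $\tau$ with a monomial of exponent $n(v)$ at each vertex $v$, and set
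\begin{equation*}
|\tau^n|=\sum_e\beta_e+|n|-\frac D2N(\tau),\qquad|\tau^n|_\kappa=|\tau^n|-\kappa N(\tau).
\end{equation*}

\medskip\noindent\textbf{Assumption (H).} We have $0<\kappa<\min(1,D/2)$, the rule is subcritical for $|\cdot|_\kappa$, and all $\beta_e$ are positive. Every tree with an edge satisfies
\begin{equation}\label{H}
|\tau|+D/2>\kappa\max(1,N(\tau)-1).
\end{equation}
No tree has $0<|\tau^n|\le\kappa$, and $|\tau^n|_\kappa\notin\Z$ when $N(\tau)\ge1$.
\medskip

For $N(\tau)\ge2$, \eqref{H} says that $\tau$ is less singular than the noise. For small generic $\kappa$, the degree conditions reduce to the familiar requirement $|\tau|>-D/2$.

The regularity structure is graded by $|\cdot|_\kappa$ and truncated at an arbitrary fixed degree. Let $\mathcal F$ be the finite set of subtrees of its trees, with monomials erased. The distance $\|Z;Z'\|_\KK$ is the least $C$ such that
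\begin{equation*}
|(\Pi_x-\Pi'_x)\tau(\phi_x^\lambda)|\le C\lambda^{|\tau|_\kappa},\qquad
|(\Gamma_{xy}-\Gamma'_{xy})\tau|_\alpha\le C\|x-y\|^{|\tau|_\kappa-\alpha}
\end{equation*}
for $x,y\in\KK$, $\lambda\le1$ and $\phi$ in the usual unit ball of $C^r$. We take $r$ large, which is immaterial by \cite[Prop.~3.32]{Hairer}.

It is convenient to write renormalisation with one variable $y_v\in\R^d$ per vertex. If $\tau$ has an edge, let $\mathcal N(\tau)$ be the set of $n$ with $n(o)=0$ and $|\tau^n|\le0$. Given constants $g$, define the distribution
\begin{equation*}
C_\tau(f)=\sum_{n\in\mathcal N(\tau)}\frac{g(\tau^n)}{n!}\int\partial^nf(y,\dots,y)\,dy .
\end{equation*}
For a smooth noise $X$ put
\begin{equation}\label{U}
U^\tau=\sum_{\mathcal S}\ \prod_{\sigma\in\mathcal S}C_\sigma\prod_{e\notin\mathcal S}K_e(y_{e_-}-y_{e_+})\prod_{v\notin\mathcal S}X(y_v).
\end{equation}
Here $\mathcal S$ runs over collections of vertex-disjoint subtrees, each with at least one edge. The last product takes the appropriate component of $X$ at the vertices carrying a noise. Apart from smooth factors, each term is a tensor product in the variables $y_{e_-}-y_{e_+}$, so it is well defined. By Leibniz's rule,
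\begin{equation*}
\boldsymbol\Pi\tau^n(\phi)=U^\tau\Big(\phi(y_o)\prod_vy_v^{n(v)}\Big)
\end{equation*}
is the renormalised lift of \cite{BHZ}. (A subtree containing a vertex but not its noise has positive degree by \eqref{H}, so it needs no counterterm.)

Suppose that a distribution $u$ is supported near the diagonal and is invariant under a lattice of simultaneous translations. Then
\begin{equation}\label{mn}
m_n:\phi\mapsto u\Big(\phi(y_o)\prod_v(y_v-y_o)^{n(v)}\Big)
\end{equation}
is periodic, and we write $\langle u\rangle_n$ for its mean. If the law of $X$ is $\Z^d$-invariant, the \textit{BPHZ constants} are defined by
\begin{equation}\label{BPHZ}
\langle\E U^\tau\rangle_n=0,\qquad n\in\mathcal N(\tau).
\end{equation}
Since $\langle C_\tau\rangle_n=g(\tau^n)$, this determines $g$ by induction on the number of edges. The same induction shows that $g$ vanishes on planted trees, because the kernels annihilate polynomials. Thus $\boldsymbol\Pi$ defines an admissible model $Z[X]$. For stationary $X$ these are the usual BPHZ constants; they do not depend on $\kappa$.

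We shall deduce Theorem~\ref{ThmMain} from a comparison theorem for noises given scale by scale. Fix $a,b>0$ with $a+b<\kappa$, and let $\mathcal Q_\nu$ be the set of cubes $\delta_\nu(z+[0,1)^d)$, $z\in\Z^d$. A \textit{layered noise} is a sum over finitely many $\nu\in\DD$,
\begin{equation*}
X=\sum_\nu X_\nu,\qquad X_\nu=\sum_{Q\in\mathcal Q_\nu}h_Q .
\end{equation*}
Here $h_Q$ is a centred random function supported within distance $C\nu$ of $Q$, with $\int h_Q=0$ if $\nu<1$, and
\begin{equation}\label{layer}
\big\|\|h_Q\|_\infty\big\|_{L^q}\le C_q\,\nu^{-D/2-(b-D/q)_+},\qquad1\le q<\infty .
\end{equation}
Two layered noises on the same probability space are \textit{$\eps$-close} if the following hold.
\begin{enumerate}
\item[(i)] For each $\nu$, the families $(h_R,h'_R)_{R\subset Q}$, indexed by $Q\in\mathcal Q_\nu$, are i.i.d.\ after translation to the origin. Here $R$ runs over cubes of all generations.
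\item[(ii)] The difference $h_Q-h'_Q$ satisfies \eqref{layer} with an extra factor $(\eps/\nu)^a$.
\end{enumerate}
For $\nu\le\eps$, condition (ii) is automatic.

\begin{theorem}\label{ThmCompare}
Assume (H). Let $(X^0,X^1)$ and $(X^1,X^2)$ be $\eps$-close pairs of layered noises, with $X^0$ and $X^2$ smooth. Then for all compact $\KK$ and all $q<\infty$,
\begin{equation*}
\big\|\,\|Z[X^0];Z[X^2]\|_\KK\big\|_{L^q}\lesssim\eps^a,
\end{equation*}
with a constant independent of $\eps$ and of the number of layers.
\end{theorem}

\section{Proof of Theorem~\ref{ThmCompare}}

Until Step 4 we consider one $\eps$-close pair $(X,X')$. We also discard the pieces $K_{e,\nu}$ with $\nu$ below some $\nu_0>0$, and compute the constants \eqref{BPHZ} for the resulting smooth kernels. Then \eqref{U} makes sense for locally bounded noises. All estimates will be uniform in $\nu_0$.

\medskip\underline{Step 1:} (A recursion in the scale)
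Let $U^\tau_\mu$ be given by \eqref{U} with $K_e$ and $X$ replaced by
\begin{equation*}
K_e^{\le\mu}=\sum_{\nu\le\mu}K_{e,\nu},\qquad X^{\le\mu}=\sum_{\nu\le\mu}X_\nu,
\end{equation*}
and with the constants unchanged. Thus $U_1^\tau=U^\tau$.

We also allow some of the noise vertices of a tree in $\mathcal F$ to be \textit{opened}. An open vertex belongs to no member of $\mathcal S$, and is filled with an arbitrary bounded function in place of the noise. It contributes neither to $N(\tau)$ nor to $|\tau|$. Expanding the products in \eqref{U} gives
\begin{equation}\label{rec}
Y^\tau_\nu:=U^\tau_\nu-U^\tau_{\nu/2}=\sum_{(E,O)\ne(\emptyset,\emptyset)}\ \prod_{e\in E}K_{e,\nu}(y_{e_-}-y_{e_+})\prod_\sigma U^\sigma_{\nu/2}.
\end{equation}
Here $E$ is a set of edges, and $O$ is a set of noise vertices, which are opened and filled with $X_\nu$. The trees $\sigma$ are the components left after removing $E$. If $\tau$ has an edge and $\mu$ is small enough, then $U^\tau_\mu=C_\tau$ when $\tau$ has no open vertex, and $U^\tau_\mu=0$ otherwise.

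\medskip\underline{Step 2:} (Norms)
A \textit{test function at scale $\mu$ near $x$} is a smooth $f$ that vanishes unless $\|y_o-x\|\le\mu$ and satisfies $\|\partial^jf\|_\infty\le\mu^{-|j|}$ for $|j|\le r$. Put
\begin{equation*}
[u]_{\mu,q}=\sup_x\Big\|\sup_f\mu^{-D}|u(f)|\Big\|_{L^q},
\end{equation*}
where the inner supremum also runs over all fillings of the open vertices that are bounded by $1$. We omit $q$ for deterministic $u$. The integer $r$ will be increased finitely many times without mention. Every distribution measured at scale $\mu$ will be supported within distance $C\mu$ of the diagonal. We use three facts.

(a) For $\nu\le\mu$ we have $[u]_{\mu,q}\lesssim[u]_{\nu,q}$. Indeed, a partition of unity in $y_o$ cuts $f$ into $O((\mu/\nu)^D)$ test functions at scale $\nu$.

(b) If there is no open vertex, the supremum over $f$ can be taken outside the $L^q$ norm. To see this, expand $f$ in a Fourier series on a box of size $C\mu$, and multiply by a fixed cut-off function. The $L^q$ norm of $u$ on the modes grows polynomially. After increasing $r$, the coefficients of $f$ decay faster than any given power, uniformly in $f$.

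(c) Let $u$ be deterministic, invariant under $\delta_\nu\Z^d$ and supported within $C\nu$ of the diagonal. For an integer $k\ge0$ set
\begin{equation*}
u^\loc(f)=\sum_{|n|<k,\ n(o)=0}\frac{\langle u\rangle_n}{n!}\int\partial^nf(y,\dots,y)\,dy .
\end{equation*}
Then
\begin{equation}\label{loc}
|\langle u\rangle_n|\lesssim\nu^{|n|}[u]_\nu,\qquad[u-u^\loc]_\mu\lesssim(\nu/\mu)^k[u]_\nu\quad(\mu\ge\nu).
\end{equation}
The first bound holds because the distribution \eqref{mn} has $[m_n]_\nu\lesssim\nu^{|n|}[u]_\nu$. For the second, Taylor expand $f$ in the non-root variables around $y_o$. Near the support of $u$, the $j$-th derivative of the remainder is $O((\nu/\mu)^k\nu^{-|j|})$, so the argument of (a) bounds its contribution. The Taylor terms give $m_n(\partial^nf(y,\dots,y))/n!$, and it remains to replace $m_n$ by its mean. If $\mathcal A$ denotes convolution with the normalised indicator of a period cell, then $m_n-\langle u\rangle_n=(1-\mathcal A)^km_n$ for $k\ge1$. Each factor $1-\mathcal A$, transposed onto a test function at scale $\mu$, gains $\nu/\mu$. This proves \eqref{loc}.

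\medskip\underline{Step 3:} (The main estimate)
Choose $\theta>0$ with $a+b+(N(\tau)+1)\theta<\kappa$ for all $\tau\in\mathcal F$. By \eqref{H}, a tree with an edge, no open vertex and $N$ noises satisfies
\begin{equation}\label{count}
|\tau|+D/2>a+b\max(1,N-1)+\theta N .
\end{equation}
Put
\begin{equation*}
q_*=\frac D{D/2+b}\in(1,2),\qquad\ell_q(N)=\theta N+(bN-D/q)_+ .
\end{equation*}
For corresponding objects $u,u'$ built from $X,X'$, write
\begin{equation*}
\pn{u}_{\mu,q}=[u]_{\mu,q}+[u']_{\mu,q}+(\mu/\eps)^a[u-u']_{\mu,q}.
\end{equation*}
By (a), $\pn u_{\mu,q}\lesssim(\mu/\nu)^a\pn u_{\nu,q}$ for $\nu\le\mu$. We claim that, with or without open vertices,
\begin{equation}\label{main}
\pn{U^\tau_\mu}_{\mu,q}\lesssim\mu^{|\tau|-\ell_q(N)},\qquad N=N(\tau),\quad q_*\le q<\infty .
\end{equation}
This is trivial for a single vertex that is open or carries no noise. We proceed by induction on the number of edges plus the number of noises, leaving the single noise vertex to the end. So let $\tau$ have an edge.

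\textit{Increments.} Every component in \eqref{rec} is covered by the induction hypothesis. If $f$ is a test function at scale $\nu$, then $f\prod_{e\in E}K_{e,\nu}$ is, on the relevant support, $O(\prod_{e\in E}\nu^{\beta_e-D})$ times such a test function in the variables of all components. There are $|E|+1$ components, and each supplies a factor $\nu^D$, so the powers of $\nu^D$ cancel against the normalisation.

Apply H\"older's inequality with exponent $qN/N_i$ to a factor containing $N_i\ge1$ noises. A filling $X_\nu$ counts as a factor with $N_i=1$ and is bounded by \eqref{layer}. Factors with $N_i=0$ have deterministic norms. The losses add up exactly, since $\ell_{qN/N_i}(N_i)=(N_i/N)\ell_q(N)$. For $Y_\nu-Y'_\nu$, replace the factors one at a time, using (ii) for the fillings. We obtain
\begin{equation}\label{incr}
\pn{Y^\tau_\nu}_{\nu,q}\lesssim\nu^{|\tau|-\ell_q(N)} .
\end{equation}

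\textit{Trees with an open vertex or without noise.} Here $U^\tau_\mu=\sum_{\nu\le\mu}Y^\tau_\nu$, and $|\tau|-\ell_q(N)>a$. If there is an open vertex, this inequality follows from \eqref{count} for the tree before opening. That tree has at least $N+1$ noises and degree at most $|\tau|-D/2$. Otherwise $N=0$ and $|\tau|>0$, so $|\tau|>\kappa$ by (H). Summing $(\mu/\nu)^a\nu^{|\tau|-\ell_q(N)}$ over $\nu\le\mu$ gives \eqref{main}.

In the remaining case $N\ge1$, there is no open vertex, and $U^\tau_\mu=C_\tau+\sum_{\nu\le\mu}Y_\nu^\tau$. We treat its fluctuation and its mean separately.

\textit{Fluctuations.} Cut a test function at scale $\mu$ into pieces at scale $\nu$, as in (a). The value of $Y^\tau_\nu$ on a piece depends only on layers of scale at most $\nu$, within distance $C\nu$. By (i), these values split into a bounded number of independent families. The same is true of the differences $Y_\nu-Y'_\nu$.

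For independent centred summands $\eta_i$ and $q>1$, the inequalities of von Bahr--Esseen and Rosenthal give
\begin{equation*}
\Big\|\sum\eta_i\Big\|_{L^q}\lesssim\sum_{s\in\{q,\,q\wedge2\}}\Big(\sum\|\eta_i\|_{L^s}^s\Big)^{1/s}.
\end{equation*}
Together with (b) and \eqref{incr}, this yields
\begin{equation}\label{fluct}
\pn{Y^\tau_\nu-\E Y^\tau_\nu}_{\mu,q}\lesssim\sum_{s\in\{q,\,q\wedge2\}}(\nu/\mu)^{D-D/s-a}\,\nu^{|\tau|-\ell_s(N)} .
\end{equation}
The total exponent of $\nu$ is
\begin{equation*}
|\tau|+D-a-\theta N-\max(D/s,bN).
\end{equation*}
Since $s\ge q_*$ and $b<D/2$, the maximum is at most $D/2+b\max(1,N-1)$. The exponent is therefore positive by \eqref{count}, and the sum over $\nu\le\mu$ is $O(\mu^{|\tau|-\ell_q(N)})$.

\textit{Means.} By (i), $e_\nu=\E Y^\tau_\nu$ is invariant under $\delta_\nu\Z^d$. By \eqref{incr} with $q=q_*$,
\begin{equation*}
\pn{e_\nu}_\nu\lesssim\nu^\omega,\qquad\omega=|\tau|-\theta N-\big(b(N-1)-D/2\big)_+ .
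\end{equation*}
Let $k$ be the least value of $|n|$ for which $|\tau^n|>0$, so that the sum defining $e_\nu^\loc$ runs over $\mathcal N(\tau)$. Condition \eqref{BPHZ} says that $C_\tau=-\sum_{\nu\le1}e_\nu^\loc$. Hence
\begin{equation}\label{mean}
\E U^\tau_\mu=\sum_{\nu\le\mu}(e_\nu-e_\nu^\loc)-\sum_{\nu>\mu}e_\nu^\loc .
\end{equation}
By \eqref{loc}, a term of the first sum has $\pn{\cdot}_\mu\lesssim(\nu/\mu)^{k-a}\nu^\omega$. We have $\omega+k>a$. If the positive part in $\omega$ vanishes, this is because $|\tau|+k>\kappa$ by (H); otherwise it is \eqref{count}. A term of the second sum has
\begin{equation*}
\pn{e_\nu^\loc}_\mu\lesssim\sum_{n\in\mathcal N(\tau)}(\nu/\mu)^{|n|}\nu^\omega,\qquad\text{where}\quad\omega+|n|\le-\theta .
\end{equation*}
Both sums in \eqref{mean} are thus $O(\mu^\omega)$, and $\omega\ge|\tau|-\ell_q(N)$. This proves \eqref{main} for $\tau$.

\textit{The single noise vertex.} Now $Y_\nu=X_\nu$ is centred. For $\nu<1$ we have $\int h_Q=0$, so we may subtract from $f$ its value at a point of $Q$. This gives \eqref{fluct} with an extra factor $\nu/\mu$; for $\nu=\mu=1$ that bound is trivial. The exponent of $\nu$ is then at least $1-a-b-\theta>0$, and \eqref{main} follows as before.

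\medskip\underline{Step 4:} (Pathwise bounds)
Let $\hat U^\tau_\mu$ be given by \eqref{U} with the kernels $K_e^{\le\mu}$ and the \textit{whole} noise. It is a sum of the $U_\mu$ obtained by opening some vertices and filling them with $\sum_{\nu>\mu}X_\nu$. On a ball of radius $C\mu$, the supremum of this filling is $O(\mu^{-D/2-b})$ in every $L^q$. For the difference of the two fillings there is an extra factor $(\eps/\mu)^a$. So \eqref{main} gives
\begin{equation}\label{full}
\pn{\hat U^\tau_\mu}_{\mu,q}\lesssim\mu^{|\tau|-(b+\theta)N}.
\end{equation}

Apply this to both pairs in the theorem. By the triangle inequality, \eqref{full} holds for the pair $(X^0,X^2)$, which we consider from now on. Let $\nu_0\to0$. The constants converge: they are polynomials in averaged expectations of unrenormalised trees, whose kernels are integrable. As the two noises are smooth, $\hat U^\tau_\mu$ converges as a distribution. By Fatou's lemma, \eqref{full} holds for the true kernels.

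Let $\mathcal M$ be the supremum of $\mu^{-D-|\tau|_\kappa}|\hat U^\tau_\mu(f)|$ over both noises, all $\tau\in\mathcal F$ and $\mu\in\DD$, and all test functions at scale $\mu$ near points of a given compact set. Define $\mathcal M'$ in the same way for the difference. Trees without noise contribute a constant to $\mathcal M$ and nothing to $\mathcal M'$. For the others,
\begin{equation*}
|\tau|-(b+\theta)N-a\ge|\tau|_\kappa+\theta .
\end{equation*}
Cover the compact set by $O(\mu^{-D})$ balls of radius $\mu$, and sum \eqref{full} over $\mu$ with $q>D/\theta$. This gives
\begin{equation}\label{M}
\|\mathcal M\|_{L^q}\lesssim1,\qquad\|\mathcal M'\|_{L^q}\lesssim\eps^a .
\end{equation}

\medskip\underline{Step 5:} (Recentring)
It remains to prove the deterministic estimate
\begin{equation}\label{det}
\|Z[X^0];Z[X^2]\|_\KK\lesssim(1+\mathcal M)^C\mathcal M',
\end{equation}
where $\mathcal M,\mathcal M'$ refer to a large neighbourhood of $\KK$.

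For an edge $e$ of $\tau^n$, let $\tau_e$ be the decorated branch above $e$, and put $\gamma_e=\beta_e+|\tau_e|_\kappa$. Let $J$ denote the Taylor polynomial at $x$ of degree less than $\gamma_e$, and put $J_e=J(K_e*\Pi_x\tau_e)$. By the definition of the model \cite[Section 6]{BHZ}, $\Pi_x\tau^n$ is obtained from $\boldsymbol\Pi$ by centring the monomials at $x$ and, at each edge, either keeping the branch or replacing it by $-J_e$.

In this expansion write $K_e=K_e^{\le\mu}+K_e^{>\mu}$ for every edge outside $\mathcal S$. Group the terms according to the subtree $\sigma\ni o$ that is reached before meeting a factor $K_e^{>\mu}$ or $-J_e$. Above an edge carrying $K_e^{>\mu}$ the terms add up to $\Pi_x\tau_e$. Therefore
\begin{equation}\label{recentre}
\Pi_x\tau^n(\phi)=\sum_{\sigma\ni o}\hat U^\sigma_\mu\Big(\phi(y_o)\prod_{v\in\sigma}(y_v-x)^{n(v)}\prod_{e\in\partial\sigma}w_e(y_{e_-})\Big),
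\end{equation}
where $\partial\sigma$ is the set of edges leaving $\sigma$ and $w_e=K_e^{>\mu}*\Pi_x\tau_e-J_e$.

We show by induction on the number of edges that $|\Pi_x\tau^n(\phi_x^\mu)|\lesssim\mu^{|\tau^n|_\kappa}$, for $\phi$ supported in any fixed ball. The constants are polynomial in $\mathcal M$. If $\tau_e$ has no noise, then $w_e=0$. Otherwise $\gamma_e\notin\Z$. By induction, $v_\nu=K_{e,\nu}*\Pi_x\tau_e$ satisfies $|\partial^jv_\nu|\lesssim\nu^{\gamma_e-|j|}$ within distance $C\nu$ of $x$. Now
\begin{equation*}
w_e=\sum_{\nu>\mu}(v_\nu-Jv_\nu)-\sum_{\nu\le\mu}Jv_\nu .
\end{equation*}
By Taylor's formula, the terms of the first sum involve only negative powers of $\nu$. Those of the second involve only positive powers. Summing gives $|\partial^jw_e|\lesssim\mu^{\gamma_e-|j|}$ within distance $C\mu$ of $x$. Inserting this in \eqref{recentre} and using the definition of $\mathcal M$ completes the induction.

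All these formulas are multilinear. Replacing one factor at a time therefore bounds the difference of the two maps $\Pi$ by the right side of \eqref{det}.

Finally, $\Gamma$ is multiplicative. On a planted tree, its norm and the norm of a difference are bounded bilinearly by those of $(\Pi,\Gamma)$ on the branch; this is the extension theorem \cite[Thm.~5.14]{Hairer}. Induction on the number of edges gives \eqref{det}. Together with \eqref{M} and H\"older's inequality, this proves Theorem~\ref{ThmCompare}.\qed

\section{The coupling}\label{SecCoupling}

We use the following theorem of Zaitsev \cite[Thm.~1.1]{Zaitsev}, put in coupling form by Strassen's theorem. Consider a sum of independent centred vectors in $\R^m$, each bounded by $t$. For every $\lambda>0$ it can be coupled with a centred Gaussian vector of the same covariance so that the two differ by more than $\lambda$ with probability at most $Ce^{-c\lambda/t}$. The constants $c,C$ depend only on $m$.

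\begin{lemma}\label{LemSplit}
Let $n$ be even, and let $\xi_1,\dots,\xi_n$ be i.i.d.\ centred vectors in $\R^m$ with identity covariance. Let $M$ be their empirical measure and
\begin{equation*}
T=\sum_{i\le n/2}\xi_i-\sum_{i>n/2}\xi_i .
\end{equation*}
There is a function $G$ of $M$, $T$ and an independent uniform variable such that $G$ is standard Gaussian, is independent of $M$, and satisfies
\begin{equation}\label{split}
\|n^{-1/2}T-G\|_{L^q}\le C_{q,m}\,n^{1/q-1/2}(\log n)^2\,\|\xi\|_{L^q},\qquad q\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta_i=\xi_i-\xi_{i+n/2}$, $A=\sum_{i\le n/2}\eta_i\otimes\eta_i$ and $t=n^{1/q}\|\xi\|_{L^q}$. Condition on the unordered pairs $\{\xi_i,\xi_{i+n/2}\}$. They determine $M$ and $A$, and given them $T$ is a sum of fixed vectors with independent random signs. Apply Zaitsev's theorem conditionally with $\lambda=(\log n)^2\max|\eta_i|$, choosing the coupling measurably. We obtain a standard Gaussian $G$, independent of the pairs, with
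\begin{equation*}
\|T-A^{1/2}G\|_{L^q}\lesssim(\log n)^2\big\|\max|\eta_i|\big\|_{L^q}\lesssim(\log n)^2\,t .
\end{equation*}
The exceptional event is negligible here. Its conditional probability is at most $Ce^{-c(\log n)^2}$, while both vectors have conditional $L^{2q}$ norm $O(\sqrt n\max|\eta_i|)$.

Next, $\E A=nI$. Write $A=A'+A''$, where $A'$ collects the terms with $|\eta_i|\le t$. We have $n\E[|\eta|^2;|\eta|>t]\lesssim t^2$, so Rosenthal's inequalities give
\begin{equation*}
\|A''\|_{L^{q/2}}\lesssim t^2,\qquad\|A'-nI\|_{L^q}\lesssim t\sqrt n+t^2 .
\end{equation*}
In operator norm,
\begin{equation*}
|A^{1/2}-A'^{1/2}|\le|A''|^{1/2},\qquad|A'^{1/2}-\sqrt nI|\le\min\big(n^{-1/2}|A'-nI|,\,|A'-nI|^{1/2}\big).
\end{equation*}
Use the first entry of the minimum if $t\le\sqrt n$, and the second otherwise. This gives $\|A^{1/2}-\sqrt nI\|_{L^q}\lesssim t$, and \eqref{split} follows. Finally, resample $G$ from its conditional law given $(M,T)$. The joint law of $(M,T,G)$ is unchanged.
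\end{proof}

Apply the lemma, with independent uniform variables, at every node $I$ of a binary tree of index sets obtained by successive halving. Then \textit{the resulting $G_I$ are i.i.d.\ and independent of the empirical measure at the root}. Indeed, condition on the empirical measures of all nodes at one depth and on the uniform variables at smaller depths. This determines the $G_I$ at smaller depths, while those at the given depth are still independent standard Gaussians.

The total sum $S_n=\xi_1+\dots+\xi_n$ can be coupled with the same accuracy. Extend the sample and let $I_k=\{1,\dots,2^kn\}$. Then $S_n=\sum_{k\ge1}2^{-k}T_{I_k}$, and $G=\sum_{k\ge1}2^{-k/2}G_{I_k}$ is standard Gaussian. Summing \eqref{split} shows that the same bound holds for $n^{-1/2}S_n-G$. By resampling, we may take $G$ to be a function of $S_n$ and an independent uniform variable.

Let $\varrho_\eps$ be a compactly supported smooth mollifier at scale $\eps$. In the next statement the law of $\varphi$ may depend on $\eps$, and $\xi$ need not be exactly normalised.

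\begin{proposition}\label{PropCoupling}
Assume (H) and $a+b<\kappa$. The limit $Z=\lim_{\eps\to0}Z[\varrho_\eps*W]$ exists in every $L^q$. Suppose that, for all $q<\infty$,
\begin{equation}\label{class}
\big\|\|\varphi\|_\infty\big\|_{L^q}\le C_q\,\eps^{-(b-D/q)_+},\qquad|\operatorname{Cov}\xi-I|\le C\eps^{D-2b}.
\end{equation}
Then $\zeta_\eps$ and $W$ can be coupled so that $\big\|\,\|Z[\zeta_\eps];Z\|_\KK\big\|_{L^q}\lesssim\eps^a$ for all $q$ and $\KK$.
\end{proposition}

\begin{proof}
We may assume that $\eps$ is small. Let $P_\nu$ be the operator that averages over the cubes of $\mathcal Q_\nu$. Pass from $\mathcal Q_\nu$ to $\mathcal Q_{\nu/2}$ by $D$ successive halvings, in a fixed pattern. This defines a binary tree of boxes $I$ in each unit cube, and with it an orthonormal Haar basis.

\underline{Construction of $W$.} Let $\bar\zeta$ equal $\eps^{-D/2}\xi_z$ on the cell $\delta_\eps(z+[0,1)^d)$. If a box $I$ contains $n\ge2$ cells, the Haar coefficient of $\bar\zeta$ on $I$ is $n^{-1/2}T_I$. The integral of $\bar\zeta$ over a unit cube is the normalised total sum. Apply the above construction to the vectors $(\operatorname{Cov}\xi)^{-1/2}\xi_z$, independently in each unit cube. Give $W$ the Haar coefficients $G_I$ and the unit cube integrals $G$. For Haar functions supported in a single cell, use new independent Gaussians. All coefficients are i.i.d.\ standard Gaussians, so $W$ is a white noise.

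\underline{Layers.} Let $\eps'\le\eps$ be dyadic. The layers of $X^1=P_{\eps'}W$ are $(P_{\nu/2}-P_\nu)W$ for $\eps'<\nu<1$, and $P_{1/2}W$ for $\nu=1$. In each case $h_Q$ is the restriction to $Q$.

For $X^0=\zeta_\eps$, use the same formulas with $\bar\zeta$ when $\nu>\eps$. At $\nu=\eps$, let $h_Q$ be the bump of \eqref{noise} indexed by $Q$, minus $1_Q\bar\zeta$. It has integral zero and satisfies \eqref{layer} by \eqref{class}. The layers with $\nu<\eps$ vanish.

Condition (i) holds for $(X^0,X^1)$. Indeed, all pieces indexed by $R\subset Q$ are functions of the bumps, uniform variables and new Gaussians attached to $Q$ and its sub-boxes.

For (ii), let $\nu>\eps$. The boxes contributing to the layer $\nu$ contain $n\asymp(\nu/\eps)^D$ cells. For $q\ge D/b$, \eqref{split} and \eqref{class} bound the $L^q$ distance between corresponding coefficients by a multiple of
\begin{equation*}
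(\eps/\nu)^{D/2-b}\log^2(2\nu/\eps)\,\nu^{-(b-D/q)}+\eps^{D-2b}\ \lesssim\ (\eps/\nu)^a\,\nu^{-(b-D/q)},
\end{equation*}
because $a<D/2-b$. For smaller $q$, use the bound at $q=D/b$. The Haar functions involved are $O(\nu^{-D/2})$, so (ii) follows. Since $X^1$ satisfies \eqref{layer}, so does $X^0$.

\underline{Conclusion.} Layer $X^2=\varrho_{\eps'}*W$ like $X^1$ for $\nu>\eps'$, and for $Q\in\mathcal Q_{\eps'}$ put
\begin{equation*}
h_Q=\varrho_{\eps'}*(1_QW)-1_QP_{\eps'}W .
\end{equation*}
The pair $(X^1,X^2)$ is $\eps$-close, since all pieces inside a cube are functions of $W$ on that cube. For the same reason $(\varrho_\eps*W,X^1)$ is $\eps$-close. Theorem~\ref{ThmCompare} with $X^0=\varrho_\eps*W$ shows that the mollified models form a Cauchy sequence. Applying it with $X^0=\zeta_\eps$, and letting $\eps'\to0$, gives the stated bound.
\end{proof}

If the noise has all moments, \eqref{class} holds for every small $b>0$, and the coupling does not involve $b$. This proves Theorem~\ref{ThmMain} for $p=\infty$.

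\section{Extension to finite moments}\label{SecFinite}

Let $D/\kappa<p<\infty$, so that $p>2$. Put $b=D/p$, $L=\eps^{-b}$ and
\begin{equation*}
\pi=L^{-1}\E\big[\|\varphi\|_\infty;\,\|\varphi\|_\infty>L\big]=o(L^{-p})=o(\eps^D).
\end{equation*}
With an independent Bernoulli variable $\chi$ of mean $\pi$, define
\begin{equation*}
\tilde\varphi=\varphi\,1_{\{\|\varphi\|_\infty\le L\}}+\frac\chi\pi\,\E\big[\varphi;\,\|\varphi\|_\infty>L\big],
\end{equation*}
omitting the last term if $\pi=0$. This function is smooth, centred and bounded by $2L$, and $\E\|\tilde\varphi\|_\infty^p=O(1)$. Hence $\big\|\|\tilde\varphi\|_\infty\big\|_{L^q}\lesssim L^{(1-p/q)_+}$. The covariance of $\int\tilde\varphi$ is $I+O(L^{2-p})$. These are exactly the conditions \eqref{class}.

Let $\tilde\zeta_\eps$ be the noise built from the $\tilde\varphi_z$. We define $Z_\eps$ as the lift of the \textit{original} noise $\zeta_\eps$, renormalised with the BPHZ constants of $\tilde\zeta_\eps$. On $\KK$ this model depends on $O(\eps^{-D})$ bumps, and $\PP(\tilde\varphi\ne\varphi)\le2\pi=o(\eps^D)$. So $Z_\eps=Z[\tilde\zeta_\eps]$ on $\KK$ with probability tending to one.

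Given $a<\kappa-b$, apply Proposition~\ref{PropCoupling} to $\tilde\zeta_\eps$ with a slightly larger exponent, and use Markov's inequality. This completes the proof of Theorem~\ref{ThmMain}.\qed

\section{Stochastic PDEs and optimality}

The coupling is made independently in each unit cube, and a model near a point depends only on the noise within a bounded distance. Theorem~\ref{ThmMain} therefore also holds for noises that are periodic in some coordinates with a large integer period: locally nothing changes.

\begin{proof}[Proof of Corollary~\ref{CorSPDE}]
In the rule for \eqref{SPDE}, a vertex carries any number of outgoing edges of order $2$, together with either a noise or at most two edges of order $1$. By induction,
\begin{equation*}
|\tau|_\kappa\ge N(\tau)(\gamma-\kappa)-2\qquad(0\le\kappa<\gamma).
\end{equation*}
This gives subcriticality, and also \eqref{H} for $N(\tau)\ge2$. Trees with an edge and $N(\tau)\le1$ have $|\tau|+D/2\ge1$. All degrees $|\tau^n|$ lie in $\gamma\Z$.

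The same bound shows that a subtree $\sigma$ with $j$ outgoing edges of order $1$ has $|\sigma|_\kappa>j-2$. So $j+|n|\le1$ whenever $|\sigma^n|_\kappa<0$. A subtree omitting the noise of one of its vertices is never negative. Thus contractions preserve the rule, and (H) holds for generic $\kappa<\gamma$.

For spatial noise, apply Theorem~\ref{ThmMain} on $\R^D$ with the time-integrated kernel. Since $D/2+\kappa<2$, the equation can be solved in modelled distributions of order less than $2$, so no monomials in time occur. On the trees that do occur, the parabolic model is the time-independent extension of the model on $\R^D$.

Choose a generic $\kappa\in(a+D/p,\gamma)$. The solution is a function of the model. Near any model whose solution exists up to time $1$, this function is Lipschitz for the uniform norm, by the contraction estimates of \cite[Thm.~7.8 and Cor.~7.12]{Hairer}. By \cite{BCCH}, its value at $Z_\eps$ solves \eqref{SPDE}, with the usual counterterms indexed by the trees with $|\tau^n|\le0$. Its value at $Z$ is the limit of the renormalised Gaussian approximations, which is $u$. The law of $Z$ does not depend on $\eps$, so neither do the laws of the Lipschitz constant and of the radius of the neighbourhood. Now apply Theorem~\ref{ThmMain} with an exponent slightly larger than $a$.
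\end{proof}

\begin{proposition}\label{PropSharp}
Let $m=1$ and $\varphi_z=\xi_z\phi$, where $\phi\ge0$ is supported in the unit cell and $\xi$ has $p$ moments. If $p<\infty$, suppose that $\PP(|\xi|>t)=t^{-p+o(1)}$ as $t\to\infty$. Then the following hold under every coupling.
\begin{enumerate}
\item In Theorem~\ref{ThmMain}, if $\KK$ has non-empty interior and $a>\kappa-D/p$, then $\PP(\|Z_\eps;Z\|_\KK\le\eps^a)\to0$.
\item In Corollary~\ref{CorSPDE}, suppose that the equation is scalar, that $\inf|V|>0$, and that $u$ almost surely exists up to time $1$, as for KPZ. If $a>\gamma-D/p$, then $\PP(\sup|u_\eps-u|\le\eps^a)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a test function $\psi\ge0$ supported in the unit cell and overlapping $\phi$, and a small $\delta>0$. We choose a point $x$ and a scale $\lambda$ at which one noise dominates the other.

If $p<\infty$, take $\lambda=\eps$ and place $x$ at the cell with the largest $|\xi_z|$ in a fixed open region. With probability tending to one,
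\begin{equation*}
\lambda^{D/2}|\zeta_\eps(\psi_x^\lambda)|\ge\eps^{-D/p+\delta},\qquad\lambda^{D/2}|W(\psi^\lambda_x)|\le\eps^{-\delta}.
\end{equation*}
The second bound holds simultaneously for all cells in the region.

If $p=\infty$, fix $x$ and take $\lambda=\eps^{1+\delta}$. Then $\lambda^{D/2}W(\psi_x^\lambda)$ is a nondegenerate Gaussian with a fixed law, while $\lambda^{D/2}\zeta_\eps(\psi_x^\lambda)\to0$ in probability.

These statements involve only the marginal laws. Since
\begin{equation*}
\|Z_\eps;Z\|_\KK\gtrsim\lambda^{D/2+\kappa}|(\zeta_\eps-W)(\psi_x^\lambda)|,
\end{equation*}
the first assertion follows.

For the second, choose a generic $\kappa$ slightly above $D/p$, and take $x$ at times between $1/2$ and $3/4$. As a modelled distribution, the right side of the equation is $V(u)$ times the noise, plus terms of degree at least $2(\gamma-\kappa)-2$. The reconstruction theorem gives
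\begin{equation*}
\lambda^2\big\langle(\partial_t-\Delta)u,\psi_x^\lambda\big\rangle=\lambda^2V(u(x))W(\psi_x^\lambda)+O(\lambda^{2(\gamma-\kappa)}),
\end{equation*}
uniformly in $x$ and small $\lambda$. The same holds for $u_\eps$ and $\zeta_\eps$. The implied constants are tight, because $Z_\eps\to Z$ in law. After integration by parts, the two left sides differ by $O(\sup|u_\eps-u|)$. Hence
\begin{equation*}
\lambda^2\big|V(u_\eps(x))\zeta_\eps(\psi_x^\lambda)-V(u(x))W(\psi_x^\lambda)\big|\lesssim\sup|u_\eps-u|+\lambda^{2(\gamma-\kappa)}.
\end{equation*}
With the above choices, the left side is at least $\eps^{\gamma-D/p+2\delta}$ with probability tending to one. For small $\delta$ and $\kappa$ close to $D/p$, the last term is of smaller order. Since $\delta$ is arbitrary, the second assertion follows.
\end{proof}

\end{document}
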